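\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\Ps}{\mathscr{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dfr}{\mathfrak{d}}
\newcommand{\cfr}{\mathfrak{c}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
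\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Manin's conjecture for nonsplit Fano threefolds of degree $24$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D45 (11G35, 14G05, 14J45)}
\setcounter{tocdepth}{1}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and equidistribution, for every smooth Fano threefold of type $(1,1,1,1)$ over a number field that has a rational point and whose four fibrations form Galois orbits of lengths one and three. The exceptional set is thin and can be Zariski dense. The points are counted in two families of lattices of rank two over a cubic extension. One family comes from a curve of genus one, the other from torsors under tori whose splitting fields vary.
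\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Manin's conjecture}

Let $X$ be a smooth Fano variety over a number field $k$ with Zariski dense rational points, and let $H$ be the height attached to an adelic metric on its anticanonical bundle. The conjecture of Manin and Peyre \cite{FMT,Pey95,Pey03,LST} asks for a thin set $Z\subset X(k)$ such that
\[
|\{P\in X(k)\smallsetminus Z: H(P)\le B\}|\sim \alpha(X)\beta(X)\tau_H(X)\,B(\log B)^{\rho(X)-1}.
\]
Here $\rho(X)$ is the rank of $\Pic(X)$, the number $\alpha(X)$ depends on the effective cone, $\beta(X)=|H^1(k,\Pic(X_{\kbar}))|$, and $\tau_H(X)$ is the volume of the closure of $X(k)$ for Peyre's Tamagawa measure $\omega_H$.

\subsection{Nonsplit varieties}

When a group acts on $X$ with an open orbit, harmonic analysis copes well with general ground fields and with a nontrivial Galois action on $\Pic(X_{\kbar})$; see \cite{FMT,BT,CLT} and the recent preprint \cite{TTT}. Without such an action, both are serious obstacles. Frei and Pieropan \cite{FP} made the universal torsor method available over number fields. Derenthal and Pieropan \cite{DP} introduced the split torsor method for nonsplit varieties, and applied it to the quartic del Pezzo surfaces of singularity type $\mathbf A_3+\mathbf A_1$. Smooth quintic del Pezzo surfaces have since been treated in the split case over number fields \cite{BD}, and in nonsplit cases with a conic bundle over $\QQ$ \cite{HBL}.

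\subsection{Fano threefolds}

The study of the conjecture for Fano threefolds goes back to \cite{Man93}. Most of the smooth cases that are known have a large automorphism group, as in \cite{BBDG}. The closest earlier result is due to Bonolis, Browning and Huang \cite{BBH}, who treat certain threefolds of bidegree $(1,2)$ in $\PP^1\times\PP^3$ over $\QQ$, following the work of Browning and Heath-Brown \cite{BHB} on a fivefold. Those varieties are split. We know of no earlier proof for a nonsplit smooth Fano threefold with finite automorphism group.

\subsection{The main result}

Let $K/k$ be a cubic field extension, with norm $N$, trace $\Tr$ and discriminant $\delta\in k^\times$, which is well defined up to squares. Let $x\mapsto x^\#$ be the quadratic map on $K$ with $xx^\#=N(x)$. Let $Y=R_{K/k}\PP^1$, so that $Y(k)=\PP^1(K)$. The sections of $\OO_Y(1,1,1)$ are the forms
\begin{equation}\label{eq:cube}
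C(x,y)=aN(x)+\Tr(bx^\#y)+\Tr(cxy^\#)+dN(y)
\end{equation}
on $K^2$, with $a,d\in k$ and $b,c\in K$. We call them \emph{cubes}, as in \cite{Bha,GS}. Cayley's hyperdeterminant is given by
\begin{equation}\label{eq:disc}
4\disc(C)=(ad-\Tr(bc))^2+4\bigl(aN(c)+dN(b)-\Tr(b^\#c^\#)\bigr).
\end{equation}
For two cubes $C_0,C_1$, we consider
\begin{equation}\label{eq:X}
X=\{(s,w)\in\PP^1\times Y: s_0C_0(w)+s_1C_1(w)=0\}.
\end{equation}
We put $f(s)=\disc(s_0C_0+s_1C_1)$, $\Gamma=\{C_0=C_1=0\}\subset Y$ and $E=\PP^1\times\Gamma$.

If $X$ is smooth, it is a form of a divisor of multidegree $(1,1,1,1)$ in $(\PP^1)^4$. It is then a Fano threefold of index $1$, degree $24$ and geometric Picard number $4$, with $h^{1,2}=1$. The four projections to $\PP^1$ are intrinsic \cite[\S2.1]{KP}. Hence \eqref{eq:X} describes every form of such a divisor that has a rational point and whose projections form Galois orbits of lengths $1$ and $3$.

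\begin{theorem}\label{thm:main}
Let $k$ be a number field, let $K/k$ be a cubic field extension, and assume that the threefold \eqref{eq:X} is smooth. Let $H$ be the height of any adelic metric on $\omega_X^{-1}$, and let
\[
Z=E(k)\cup\{(s,w)\in X(k):\delta f(s)\text{ is a square in }k\}.
\]
Then, as $B\to\infty$,
\[
|\{P\in X(k)\smallsetminus Z:H(P)\le B\}|\sim \tfrac12\,\tau_H(X)\,B\log B,
\]
and these points become equidistributed in $X(\A)$ with respect to $\omega_H$. We have $\rho(X)=2$, $\alpha(X)=1/2$ and $\beta(X)=1$, so this is the prediction of Manin and Peyre.
\end{theorem}

\begin{remark}
If $\delta f(s)$ is a nonzero square and the fibre $X_s$ has a rational point, then $X_s$ is a toric surface of Picard number $2$. By \cite{BT}, it contains $\gg B\log B$ points of height at most $B$. Suppose that $\Gamma(k)\neq\emptyset$ and that the curve $r^2=\delta f(s)$ has infinitely many rational points. Then there are infinitely many such fibres, and no proper closed subset can replace $Z$. Geometric exceptional sets of Fano threefolds are studied in \cite{Gao}.
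\end{remark}

For $P=(s,w)\in X(k)$, let $H(s)$ and $H(w)$ be the standard heights on $\PP^1(k)$ and $\PP^1(K)$, and put
\[
m(P)=H(w)/H(s).
\]
Let $\omega_X$ be the Tamagawa measure of the anticanonical height $H(w)H(s)=m(P)H(s)^2$; from now on, $\omega$ always denotes a measure. We deduce Theorem~\ref{thm:main} from a statement in the spirit of Peyre's ``all the heights'' question \cite{Pey21}.

\begin{theorem}\label{thm:boxes}
Let $\phi\in C(X(\A))$ and $\psi\in C_c(\RR_{>0}^2)$. Let $M,T\to\infty$ with $\log M/\log T\to\theta$, where $0<\theta<\infty$ and $\theta\ne2$. Then
\[
\frac1{MT^2}\sum_{P\in X(k)\smallsetminus Z}\phi(P)\,\psi\Bigl(\frac{m(P)}M,\frac{H(s)}T\Bigr)\longrightarrow \omega_X(\phi)\iint\psi(a,t)\,t\dd a\dd t .
\]
\end{theorem}

We obtain no explicit error term. We also do not treat the other Galois actions on the four projections. In particular, the forms of Picard number one are beyond this method.

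\subsection{Strategy of proof}

As in \cite{BHB,BBH}, the count is divided into two ranges. In each of them, the points of $X$ become points of $\PP^1(K)$ that are short with respect to a varying lattice.

For $M<T^2$, we view $X$ as the blow-up of $Y$ along $\Gamma$. The points of $\Gamma$ modulo ideals of norm about $M$ give about $M^2$ lattices, each with about $T^2/M$ points.

For $M>T^2$, we use the fibration of $X$ into sextic del Pezzo surfaces. A smooth fibre with a rational point is the quotient of an open subset of $Y$ by a one-dimensional torus that splits over $k(\sqrt{\delta f(s)})$; see Section~\ref{sec:geometry}. The split torsor method avoids nonsplit tori. Here we keep them, and we integrate over their adelic quotients instead of constructing fundamental domains. This gives about $T^4$ lattices, each with about $M/T^2$ points.

The two ranges meet exactly. In rank two, every lattice satisfies an upper bound of the right order (Section~\ref{sec:lattices}), so the transition and the extreme ranges are negligible (Section~\ref{sec:param}). An asymptotic formula holds only for lattices that are not too skew. The main observation is that a skew lattice of either family produces a point of $X$ of unusually small height, and the upper bound from the other family shows that such points are rare. This is carried out in Sections~\ref{sec:first} and~\ref{sec:second}. The Tamagawa numbers of the fibres are averaged in Section~\ref{sec:arithmetic}, and Section~\ref{sec:completion} finishes the proof.

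\subsection{Notation}

We write $\A$ and $\A_K$ for the adeles of $k$ and $K$, and $|\cdot|$, $|\cdot|_K$ for their idele norms. Local absolute values are normalized so that the product formula holds. The letter $v$ denotes a place of $k$, the letter $\p$ a prime of $k$, and $\N$ the absolute norm. Let $K_v=K\otimes k_v$. For $z\in K_v^2$, let $\|z\|_v$ be the product of the maximum norms of $z$ at the places above $v$, and let $\|z\|=\prod_v\|z\|_v$. For $s\in k_v^2$, we use the maximum norm.

Over $\kbar$, an element $x$ of $K$ has components $x_1,x_2,x_3$. We let $(i,j,l)$ run over the cyclic permutations of $(1,2,3)$, so that $x^\#_i=x_jx_l$. A \emph{line} is a curve in $Y_{\kbar}=(\PP^1)^3$ along which only one coordinate varies.

Let $\omega_Y$ and $\omega_{\PP^1}$ be the Tamagawa measures of the heights $H(w)^2$ and $H(s)^2$. Local factors carry an index $v$. We fix a finite set $\Sigma_0$ of places that contains the archimedean ones and those dividing $2\delta$, and is so large that all constructions of Section~\ref{sec:geometry} have good reduction outside it. Implied constants may depend on $X$, on the test functions and on $\epsilon$. The symbol $\epsilon$ denotes an arbitrarily small positive number, not always the same one.

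\section{The threefolds and their torsors}\label{sec:geometry}

\subsection{Normal forms}

For $\gamma\in\GL_2(K)$, we have $\disc(C\circ\gamma)=N(\det\gamma)^2\disc(C)$. Let
\[
I_\Delta(x,y)=\Tr(x^\#y)+\Delta N(y),\qquad S_\Delta=\{I_\Delta=0\}\subset Y.
\]
Then $\disc(I_\Delta)=\Delta$ and $2\sqrt\Delta\,I_\Delta=N(x+\sqrt\Delta y)-N(x-\sqrt\Delta y)$. For $\Delta\ne0$, the surface $S_\Delta$ is a smooth sextic del Pezzo surface. The surface $S_0$ has a single node, at $x=0$. The next lemma is a variant of the reduction of cubes in \cite{Bha,GS}.

\begin{lemma}\label{lem:normal}
Let $R$ be a field containing $k$, or $R=\OO_\p$ with $\p\notin\Sigma_0$. Let $K_R$ be $K\otimes R$ or $\OO_K\otimes R$, respectively. Let $C$ be a cube over $R$ with a zero in $Y(R)$ that lies, over the residue field, on no line of $\{C=0\}$. For every $\Delta\in\disc(C)R^{\times2}$, there is a $\gamma\in\GL_2(K_R)$ with $C\circ\gamma\in R^\times I_\Delta$.
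\end{lemma}

\begin{proof}
Move the zero to $(1,0)$, so that $a=0$ in \eqref{eq:cube}. On the $i$-th line through this point, $C$ restricts to $b_iy_i$. Hence $b$ is a unit, and we may scale $y$ to obtain $b=1$. The substitution $x\mapsto x+\lambda y$ replaces $c$ by $c+\Tr(\lambda)-\lambda$. As $2$ is a unit, we can reach $c=0$. Finally, $I_\Delta(x,\mu y)=\mu I_{\mu^2\Delta}(x,y)$ for $\mu\in R^\times$.
\end{proof}

\subsection{The threefolds}

\begin{lemma}\label{lem:geometry}
Let $X$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item[(i)] The curve $\Gamma$ is smooth of genus one and has degree $2$ over each factor of $Y_{\kbar}$. The threefold $X$ is the blow-up of $Y$ along $\Gamma$, with exceptional divisor $E$.
\item[(ii)] The quartic form $f$ is separable. Over its field of definition, each singular fibre $X_s$ is carried to $S_0$ by a linear change of $(x,y)$.
\item[(iii)] No $k$-point of a smooth fibre lies on a line of that fibre.
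\end{enumerate}
\end{lemma}

\begin{proof}
For (i), see \cite[\S2.1]{KP}. For (ii), work over $\kbar$ and put a singular point of $X_s$ at $(0,1)$. The equation of $X_s$ becomes $aN(x)+\Tr(bx^\#y)=0$. If some $b_i$ vanished, then $X_s$ would be singular along a curve. That curve would meet $\Gamma$, which is an ample divisor on $X_s$, and $X$ would be singular there. So $b$ is a unit, and the substitution $y\mapsto b^{-1}(y-ax/3)$ gives $I_0$. In particular, the singular point is unique, so the same substitutions can be made over the field of definition. Since $X$ is smooth, the other cubes of the pencil have $d\ne0$. By \eqref{eq:disc}, the zero of $f$ at $s$ is simple.

For (iii), a $k$-point on one line lies on lines in all three directions, because $K$ is a field. It is then a singular point.
\end{proof}

\subsection{A torsor}

Let $J$ be a $2\times2$ matrix of trace zero, and define $\Delta$ by $J^2=\Delta/\delta$. For $z\in K^2$, we define $\pi(J,z)=(x,y)$ by
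\[
x_i=\det(z_j,Jz_l),\qquad y_i=\det(z_j,z_l)/\sqrt\delta .
\]
The first expression is symmetric in $j,l$ and the second is alternating, so $\pi$ is defined over $k$. For $t\in K^\times$ and $g\in\GL_2$,
\begin{equation}\label{eq:equivariance}
\pi(J,tz)=t^\#\pi(J,z),\qquad \pi(gJg^{-1},gz)=\det(g)\,\pi(J,z).
\end{equation}
If $J=\diag(r,-r)$, $\sqrt\Delta=r\sqrt\delta$ and $z=(z',z'')$, then
\begin{equation}\label{eq:cox}
x_i+\sqrt\Delta\,y_i=-2rz''_jz'_l,\qquad x_i-\sqrt\Delta\,y_i=-2rz'_jz''_l .
\end{equation}
Hence $I_\Delta(\pi(J,z))=0$ identically.

We call $z\in Y$ \emph{stable} for $J$ if no two of $z_1,z_2,z_3$ span the same eigenline of $J$. Equivalently, $(x_i,y_i)\ne(0,0)$ for all $i$. Let $Y_J\subset Y$ be the stable locus, let $\UU$ be the variety of stable pairs $(J,z)$, and let $\Ss=\{(\Delta,w):w\in S_\Delta\}$.

\begin{lemma}\label{lem:torsor}
The map $\UU\to\Ss$ is a $\PGL_2$-torsor. It is surjective on points over every field containing $k$, and over $\OO_\p$ for $\p\notin\Sigma_0$.
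\end{lemma}

\begin{proof}
We check over $\kbar$ that the map is a submersion whose fibres are single free orbits. For $\Delta\ne0$, the formulas \eqref{eq:cox} are the usual presentation of the sextic del Pezzo surface by its six Cox coordinates. They identify $S_\Delta$ with the free quotient of $Y_J$ by the centralizer of $J$.

If $J(z',z'')=(z'',0)$, then $x_i=-z_j''z_l''$. In the coordinates $t_i=z_i'/z_i''$, of which at most one is infinite, we have $\sqrt\delta\,y_i/x_i=t_l-t_j$. The centralizer acts by translations, and the quotient is the smooth locus of $S_0$.

If $J=0$, the $z_i$ are three distinct points. These triples form one free orbit, which maps to the node. Here $J\mapsto x$ is a linear isomorphism, and $x$ is a system of coordinates on $\Ss$, which is given by $\Delta=-\Tr(x^\#)$ in the chart $y=1$.

The fibre over a point defined over a field $R$ is a $\PGL_2$-torsor whose conic has a point over $K\otimes R$. A conic with a point of odd degree is split, so this torsor is trivial. Over $\OO_\p$, we use Lang's theorem and Hensel's lemma.
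\end{proof}

\begin{lemma}\label{lem:automorphisms}
Let $R\supset k$ be a field, and let $J$ be defined over $R$ with $\Delta\ne0$. For $u\in K_R[J]^\times$, there is an $\iota(u)\in\GL_2(K_R)$ with
\[
\pi(J,uz)=\iota(u)\pi(J,z),\qquad \det\iota(u)=(\det u)^\#.
\]
Every element of $\GL_2(K_R)$ that preserves $S_\Delta$ has the form $\lambda\iota(u)$ or $\diag(1,-1)\lambda\iota(u)$ with $\lambda\in K_R^\times$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:cox}. The automorphisms of $S_\Delta$ that fix its three conic classes form a group with two components. The identity component is a torus that acts simply transitively on the complement of the lines, and $\diag(1,-1)$ lies in the other component. Let $A$ be in the torus. Choose $z\in Y(R)$ such that no $z_i$ is an eigenline. By Lemma~\ref{lem:torsor}, $A\pi(J,z)=\pi(J,\tilde z)$ in $Y(R)$ for some $\tilde z$ of the same kind. Both vectors generate $K_R^2$ over $K_R[J]$, so $\tilde z=uz$ with a unit $u$. Then $A$ and $\iota(u)$ agree on $S_\Delta$, hence on $Y$.
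\end{proof}

\section{Lattices of rank two}\label{sec:lattices}

Let $\widehat Y$ be the space of vectors in $\A_K^2$ that are nonzero at all places and primitive at almost all places, modulo the ideles $\A_K^1$ of norm one. The norm $r=\|z\|$ identifies it with $Y(\A)\times\R_{>0}$. It contains $Y(k)$, and $\GL_2(\A_K)$ acts on it. For $g$ in this group, put
\[
\vol(g)=|\det g|_K^{-1},\qquad \min(g)=\min_{w\in Y(k)}\|gw\|.
\]
Let $\sigma=\omega_Y\otimes r\dd r$. A \emph{compact family} is a set of continuous functions on $\widehat Y$ that is relatively compact for the supremum norm and has supports in one compact set.

\begin{lemma}\label{lem:lattice}
Uniformly in $g\in\GL_2(\A_K)$, the following hold.
\begin{enumerate}
\item[(i)] The number of $w\in Y(k)$ with $\|gw\|\le1$ is $\ll1+\vol(g)$.
\item[(ii)] For $F$ in a compact family, as $\vol(g)\min(g)\to\infty$,
\[
\sum_{w\in Y(k)}F(gw)=\vol(g)(\sigma(F)+o(1)).
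\]
\end{enumerate}
Moreover, $\sigma(F\circ g)=\vol(g)\sigma(F)$. The same statements hold with $k$ and $\PP^1$ in place of $K$ and $Y$.
\end{lemma}

\begin{proof}
This is Schanuel's argument. By reduction theory, after multiplying $g$ on the right by an element of $\GL_2(K)$, we have $g=g'a$. Here $g'$ lies in a fixed compact set, and $a=\diag(a_1,a_2)$ has positive real entries at the archimedean places. The numbers $X_i=|a_i|_K^{-1}$ satisfy
\begin{equation}\label{eq:reduction}
X_1\gg X_2,\qquad X_1X_2\asymp\vol(g),\qquad X_2\asymp\vol(g)\min(g).
\end{equation}
Every $w$ with $\|gw\|\ll1$ has a representative $z=(z',z'')\in\OO_K^2$ whose content lies in a fixed finite set of ideals, and for which all conjugates of $a_1z'$ and $a_2z''$ are bounded. If $X_2$ is small, this forces $z''=0$, which gives one point. Otherwise there are $O(X_1X_2)$ such vectors. This proves (i).

For (ii), we may absorb $g'$ into $F$. By approximation, it suffices to treat a single $F$ that depends only on $r$ and on finitely many places. Write $F(z)=\int_{\A_K^1}\Phi(tz)\dd t$, where $\Phi$ is continuous and compactly supported on the nonzero vectors at finitely many places, and is the indicator of the primitive vectors at the others. Then
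\[
\sum_wF(aw)=\int_{\A_K^1/K^\times}\sum_{z\in K^2}\Phi(taz)\dd t,
\]
and the domain of integration is compact. Dropping the primitivity conditions at primes of norm larger than $Q$ changes the inner sum by $O(X_1+X_1X_2/Q)$. What remains is a Riemann sum whose mesh tends to zero. Hence the inner sum is $X_1X_2(\int_{\A_K^2}\Phi+o(1))$.

This proves (ii) with a measure that is induced by the Haar measure of $\A_K^2$, and that therefore transforms as stated. For scalar $g$, the equidistribution theorem for the flag variety $Y$ \cite[\S6]{Pey95} identifies this measure with $\sigma$.
\end{proof}

Next we need a uniform version of Ekedahl's sieve \cite{Eke}. Let $\Sigma\supset\Sigma_0$ be finite, and let $W_\p\subset Y(\FF_\p)$ for $\p\notin\Sigma$. We denote by $1_W$ the indicator of the points of $\widehat Y$ that reduce into no $W_\p$. For a form $G$ on the $k_v$-vector space $K_v^2$, let $\|G\|_v$ be the largest absolute value of its coefficients with respect to a fixed $k$-basis of $K^2$.

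\begin{prop}\label{prop:sieve}
Fix $\Sigma$, a compact family, and $A,\eta>0$. Let $B\ge2$, and assume that
\[
\vol(g)\le B^A,\qquad \vol(g)\min(g)\ge B^\eta .
\]
Let $G$ be a squarefree section of $\OO_Y(2,2,2)$ with $\prod_v\|G\circ g_v^{-1}\|_v\le B^A$. Assume that each $W_\p$ lies on a divisor of multidegree $(2,2,2)$. Assume also that, for all but $A\log B$ primes, $W_\p$ lies in the singular locus of the reduction of the divisor of $G\circ g_\p^{-1}$. Then, for $F$ in the family and every fixed large $Q$, as $B\to\infty$,
\[
\sum_{w\in Y(k)}(F1_W)(gw)=\vol(g)\Bigl(\sigma(F1_W)+O\Bigl(\sum_{\N\p>Q}\frac{|W_\p|}{\N\p^3}\Bigr)+o(1)\Bigr).
\]
\end{prop}

\begin{proof}
There are finitely many possibilities for the $W_\p$ with $\N\p\le Q$, so Lemma~\ref{lem:lattice} handles these conditions. The remaining conditions change $\sigma(F1_W)$ by at most the stated error. It remains to count the $w$ with $\|gw\|\ll1$ that violate one of them.

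We reduce $g$ as in \eqref{eq:reduction} and transform $G$ accordingly. Then $1\ll X_i\ll B^A$, so the coefficient vector of $G$ has height $B^{O(1)}$. Identify $\OO_K^2$ with $\OO_k^6$ up to finite index, and let $L=B^{\eta/3}$. The representatives $z$ lie in $O(\vol(g)/L^6)$ translates of a cube with about $L$ elements in each coordinate. We count in one of these cubes.

A prime with $Q<\N\p\le L$ excludes $O(L^6|W_\p|/\N\p^3)$ vectors. For $\N\p>L$, each residue class is met $O(1)$ times in each coordinate. So a nonzero polynomial of bounded degree modulo $\p$ has $O(L^5)$ zeros in the cube. Any set of $O(\log B)$ such primes therefore excludes $O(L^5\log B)$ vectors.

After a bounded change of the coordinates $\zeta_1,\dots,\zeta_6$ and a scaling, $G$ is monic of degree $6$ in $\zeta_6$. It is $\p$-integral for all but $O(\log B)$ primes. Its discriminant $R(\zeta_1,\dots,\zeta_5)$ with respect to $\zeta_6$ is a nonzero polynomial, because $G$ is squarefree. At a singular point modulo one of the remaining primes, both $G$ and $R$ vanish modulo $\p$. There are $O(L^5)$ vectors with $R=0$. Each $(\zeta_1,\dots,\zeta_5)$ with $R\ne0$ allows $O(\log B)$ primes, and each such prime of norm larger than $L$ allows $O(1)$ values of $\zeta_6$. The total is $O(L^5\log B)=o(L^6)$.
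\end{proof}

\section{Arithmetic functions}\label{sec:arithmetic}

Let $\Ps$ be the set of $s\in\PP^1(k)$ for which $\delta f(s)$ is not a square, and let $\Ps(T)$ be its subset with $H(s)\le T$. The complement of $\Ps$ is thin, so it has density zero. For $s\in\Ps$, let $\chi_s$ be the character of $k(\sqrt{\delta f(s)})/k$. For $\p\notin\Sigma_0$, divisibility of $f(s)$ refers to a representative of $s$ that is primitive at $\p$. With a sufficiently large constant $c$, put
\[
\LL(s)=L(1,\chi_s)\prod_{\p\mid f(s)}\Bigl(1+\frac c{\N\p}\Bigr).
\]

\begin{lemma}\label{lem:L}
We have $\sum_{s\in\Ps(T)}\LL(s)^2\ll T^2$. Moreover, fix $\epsilon>0$ and let first $T\to\infty$ and then $Q\to\infty$. For a proportion of $\Ps(T)$ that tends to $1$, we have
\[
\Bigl|\sum_{\N\p>Q}\frac{\chi_s(\p)}{\N\p}\Bigr|+\sum_{\N\p>Q,\ \p\mid f(s)}\frac1{\N\p}\le\epsilon,
\]
and $\p^2\nmid f(s)$ for all $\p$ with $\N\p>Q$.
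\end{lemma}

\begin{proof}
We approximate $L(1,\chi_s)$ by a short Euler product, as is done over $\QQ$ in \cite{GrS}. The zero density estimate \cite{Wei83,LOT} states that the $L$-functions of the primitive ray class characters of $k$ with conductor of norm at most $U$ have together $O(U^{c_k(1-\beta)})$ zeros with real part at least $\beta$ and imaginary part in $[-U,U]$. Our conductors have norm $O(T^4)$. Hence, apart from $O(T^{1/4})$ characters, there is a zero-free strip of fixed width up to height $T$. For the other characters, the explicit formula gives
\[
\sum_{\N\p>y}\chi(\p)/\N\p=o(1),\qquad y=(\log T)^A,
\]
with a suitable constant $A\ge2$.

Represent the points $s$ by vectors of bounded content in a cube in $\OO_k^2$ with $O(T^2)$ elements. Let $\xi_\p(s)$ be the Legendre symbol of $\delta f(s)$ modulo $\p$. By Hasse's bound, its mean over $\FF_\p^2$ is $O(\N\p^{-1/2})$. Prescribing $\chi_s$ therefore excludes a positive proportion of the residue classes at every large unramified prime. By the large sieve \cite[Ch.~12]{Ser}, each character occurs for $O(T^{3/2}\log T)$ points $s$. Since $\LL(s)\ll T^\epsilon$, the exceptional characters can be ignored.

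For the remaining $s$, the prime divisors of $f(s)$ with $\N\p>y$ have reciprocal sum $o(1)$. Hence, with suitable constants $c',Q_0$,
\[
\LL(s)^2\ll\prod_{Q_0<\N\p\le y}\Bigl(1+\frac{2\xi_\p(s)+c'1_{\p\mid f(s)}}{\N\p}\Bigr).
\]
We sum this positive function over the whole cube and expand the product. By Rankin's trick, the moduli of norm larger than $T^{\epsilon}$ contribute $o(1)$ for each $s$. The smaller moduli can be replaced by their complete means. The result is $\ll T^2\prod_\p(1+O(\N\p^{-3/2}))\ll T^2$.

In the same way, $\sum_{Q<\N\p\le y}\xi_\p(s)/\N\p$ has mean square $O(1/Q)+o(1)$, and $\sum_{Q<\N\p\le y,\,\p\mid f(s)}1/\N\p$ has mean $O(1/Q)+o(1)$. This gives the stated inequality.

Finally, $\p^2\mid f(s)$ implies $\N\p\ll T^2$, and it places $s$ in one of at most four classes in $\PP^1(\OO_k/\p^2)$. Each class contains $O(1+T^2/\N\p^2)$ points, by Lemma~\ref{lem:lattice}(i) over $k$. The sum over $\N\p>Q$ is $O(T^2/\log T+T^2/Q)$.
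\end{proof}

We shall use the following elementary fact twice.
\begin{equation}\label{eq:ternary}
\parbox{0.85\linewidth}{For a nondegenerate ternary quadratic form $q$ over $k_v$, the Leray volume of $\{q=D\}$ in a fixed bounded set is bounded in $D$. If $q$ is unimodular, $\p\nmid2$ and $D\in\OO_\p$, the volume is $1+O(1/\N\p)$ in $\OO_\p^3$ and $O(1/\N\p)$ in $\p\OO_\p^3$.}
\end{equation}
Indeed, $q$ is a submersion on the vectors of norm about $1$, and scaling by $a$ multiplies the Leray volume by $|a|_v$. One sums a geometric series.

The restriction of $m$ to a smooth fibre $X_s$ is an anticanonical height. Let $\omega_s$ be its Tamagawa measure, which is zero if $X_s(\A)=\emptyset$. The local factors satisfy
\begin{equation}\label{eq:fubini}
\omega_{X,v}=\int\omega_{s,v}\dd\omega_{\PP^1,v}(s).
\end{equation}
Sextic del Pezzo surfaces satisfy the Hasse principle \cite[\S30]{Man86}. So if $\omega_s\ne0$, then $X_s\cong S_{f(s)}$ by Lemmas~\ref{lem:normal} and~\ref{lem:geometry}. By Lemma~\ref{lem:torsor}, $X_s$ is then the quotient of $Y_J$ by a one-dimensional torus with character $\chi_s$. As $Y\smallsetminus Y_J$ has codimension $2$, the Artin $L$-function of $\Pic((X_s)_{\kbar})$ is $\zeta_K\cdot L(\cdot,\chi_s)$.

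\begin{prop}\label{prop:average}
For $s\in\Ps$, we have $\omega_s(1)\ll\LL(s)$. If $\phi\in C(X(\A))$ depends on finitely many places and $\Psi\in C_c(\RR_{>0})$, then
\[
\frac1{T^2}\sum_{s\in\Ps}\omega_s(\phi)\Psi(H(s)/T)\longrightarrow\omega_X(\phi)\int\Psi(t)\,t\dd t.
\]
\end{prop}

\begin{proof}
The critical points of $X\to\PP^1$ are nondegenerate by Lemma~\ref{lem:geometry}. By \eqref{eq:ternary}, the measures $\omega_{s,v}$ have bounded mass, and they vary continuously away from the roots of $f$. For $\p\notin\Sigma_0$, the mass is $1+O(1/\N\p)$. If also $\p\nmid f(s)$, it is
\[
\frac{|X_s(\FF_\p)|}{\N\p^2}=1+\frac{a_\p+\chi_s(\p)}{\N\p}+\frac1{\N\p^2},
\]
where $a_\p$ is the number of primes of $K$ of degree one above $\p$. This gives the first claim.

Let $\Sigma$ consist of the archimedean places and the primes of norm at most $Q$. Let $d_k$ be the discriminant of $k$, and let $\zeta_K^\Sigma$ be $\zeta_K$ without its factors above $\Sigma$. For large $Q$, put
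\[
\Theta_Q(s)=\frac{\Res_1\zeta_K^\Sigma}{|d_k|}\int\phi\prod_{v\in\Sigma}\dd\omega_{s,v}.
\]
Then $\omega_s(\phi)=\Theta_Q(s)\Pi_Q(s)$ with
\[
\log\Pi_Q(s)=\sum_{\N\p>Q}\frac{\chi_s(\p)}{\N\p}+O\Bigl(\frac1Q+\sum_{\N\p>Q,\ \p\mid f(s)}\frac1{\N\p}\Bigr).
\]
The function $\Theta_Q$ on $\PP^1(\A)$ is bounded, and it is continuous outside a closed null set. So equidistribution on $\PP^1$ gives our formula for $\Theta_Q$, with $\omega_{\PP^1}(\Theta_Q)$ in place of $\omega_X(\phi)$. By \eqref{eq:fubini}, this constant tends to $\omega_X(\phi)$ as $Q\to\infty$, because $\Pic(X_{\kbar})$ has the $L$-function $\zeta_k\zeta_K$.

By Hasse's bound, $\omega_{\PP^1}(|\Theta_Q|^2)\ll\prod_\p(1+O(\N\p^{-3/2}))\ll1$. Hence both $\Theta_Q(s)$ and $\omega_s(\phi)$ have bounded mean square. By Lemma~\ref{lem:L}, $\Pi_Q$ tends to $1$ in density. The Cauchy--Schwarz inequality now shows that the mean of $|\omega_s(\phi)-\Theta_Q(s)|$ tends to zero as $T\to\infty$ and then $Q\to\infty$.
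\end{proof}

\section{Parameterization}\label{sec:param}

In this section, we construct the two families of lattices and derive upper bounds from them.

\subsection{Lattices from the blow-up}\label{sec:cells}

For $w\in Y(k_v)$ with representative $z$, let
\[
d_v(w)=\max\{|C_0(z)|_v,|C_1(z)|_v\}/\|z\|_v.
\]
A point $P=(s,w)\in X(k)\smallsetminus E$ has $s=(C_1(w):-C_0(w))$. Therefore
\begin{equation}\label{eq:m}
m(P)=\prod_vd_v(w)^{-1}\gg1,\qquad \omega_{X,v}=d_v^{-1}\omega_{Y,v}.
\end{equation}

Let $\Sigma\supset\Sigma_0$ be finite. Let $\mm$ be an ideal prime to $\Sigma$, and let $\xi\in\Gamma(\OO_k/\mm)$. The \emph{cell} $(\mm,\xi)$ consists of the $w\in Y(\A)$ with $w\equiv\xi\pmod\mm$ and $d_\p(w)=\N\p^{-v_\p(\mm)}$ for all $\p\notin\Sigma$. The cells are disjoint. They cover $Y(k)\smallsetminus\Gamma$ and almost all of $Y(\A)$. Hasse's bound gives
\begin{equation}\label{eq:numbercells}
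|\Gamma(\OO_k/\mm)|=\N\mm\prod_{\p\mid\mm}(1+O(\N\p^{-1/2})),\qquad \sum_{\N\mm\le M}|\Gamma(\OO_k/\mm)|\ll M^2.
\end{equation}

For $\p^e\,\|\,\mm$ with $e\ge1$, choose a uniformizer $\varpi$, and a matrix in $\GL_2(\OO_K\otimes\OO_\p)$ that moves a lift of $\xi$ in $\Gamma(\OO_\p)$ to $(1,0)$. Let $g_\p$ be this matrix multiplied on the left by $\diag(1,\varpi^{-e})$. Put $g_v=1$ at all other places. The resulting $g=g_{\mm,\xi}$ satisfies $\vol(g)=\N\mm^{-3}$, and $\|gw\|=H(w)$ for rational $w$ in the cell.

The cell is defined by $1_W(gw)=1$ for the following sets. For $\p\nmid\mm$, we take $W_\p=\Gamma(\FF_\p)$. For $\p\mid\mm$, we take the union of the divisor $N(x)=0$ and an affine line in its complement, namely the tangent line of $\Gamma$ in the rescaled coordinates. In both cases, $W_\p$ lies on a divisor of multidegree $(2,2,2)$.

\begin{lemma}\label{lem:upperI}
Let $1\ll M\ll T^2$. There are $O(MT^2)$ points $P\in X(k)\smallsetminus E$ with $m(P)\asymp M$ and $H(s)\ll T$. For a fixed place $v$ and $0<\nu<1$, only $O_v(\nu MT^2)$ of them have $d_v(w)\le\nu$.
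\end{lemma}

\begin{proof}
Let $\Sigma=\Sigma_0\cup\{v\}$, and let $v'\in\Sigma$ and $n\ge0$. As $\Gamma$ is smooth, the set where $d_{v'}\asymp2^{-n}$ is covered by $O(2^n)$ balls of radius $O(2^{-n})$ for $|\cdot|_{v'}$. As above, each ball gives a matrix $g_{v'}$ whose determinant has absolute value about $2^{3n}$, with $\|g_{v'}z\|_{v'}\asymp\|z\|_{v'}$ on the ball.

Fix an exponent for each place of $\Sigma$, and let $n$ now be their sum. Then $\N\mm\asymp2^{-n}M$, so \eqref{eq:numbercells} leaves $O(2^{-n}M^2)$ choices of a cell and of balls. Since $H(w)\ll MT$, Lemma~\ref{lem:lattice}(i) bounds the number of points for each choice by $O(1+(MT)^2/M^3)=O(T^2/M)$. Summing over the exponents gives both claims.
\end{proof}

\subsection{Lattices from the torsors}

In this subsection, let $s\in k^2$ satisfy $\Delta=f(s)\ne0$ and $X_s(k)\ne\emptyset$. Put
\[
J=\begin{pmatrix}0&\Delta/\delta\\1&0\end{pmatrix},
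\]
and let $\TT$ be the centralizer of $J$ in $\PGL_2$. By Lemmas~\ref{lem:normal} and~\ref{lem:geometry}, some $\gamma\in\GL_2(K)$ maps $S_\Delta$ onto $X_s$. By Lemma~\ref{lem:torsor}, we obtain a bijection
\begin{equation}\label{eq:bijection}
Y_J(k)/\TT(k)\to X_s(k),\qquad z\mapsto\gamma\pi(J,z).
\end{equation}
We have no bound for $\gamma$. The next lemma makes such a bound unnecessary.

Choose an idele $\rho$ such that each $\rho_v$ is the square of an element of absolute value $\|s\|_v$, with $\rho_v=1$ for almost all $v$. Then $|\rho|=H(s)^2$, and $\Delta_v=\Delta/\rho_v^2$ is the value of $f$ at a representative of $s$ of norm $1$.

\begin{lemma}\label{lem:adelic}
There are compact sets $\mathcal G_v\subset\GL_2(K_v)$, independent of $s$ and equal to $\GL_2(\OO_K\otimes\OO_\p)$ outside $\Sigma_0$, with the following property. There are $\gamma_v\in\mathcal G_v$ mapping $S_{\Delta_v}$ onto $X_s$, and elements $\lambda\in\A_K^\times$ and $u\in\A_K[J]^\times$, such that
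\[
\gamma\pi(J,z)=\lambda_v\gamma_v\pi(J/\rho_v,u_vz)\quad\text{for all }v,\qquad |\lambda\det u|_K\asymp H(s)^3 .
\]
\end{lemma}

\begin{proof}
For $\p\notin\Sigma_0$, every fibre modulo $\p$ has a point on none of its lines, by the Lang--Weil estimate. So Hensel's lemma and Lemma~\ref{lem:normal} provide $\gamma_\p$. For almost all $\p$, we take $\gamma_\p=\gamma$.

For $v\in\Sigma_0$, the set of vectors of norm $1$ whose fibre has a $k_v$-point is compact. Each of these fibres, singular or not, has a smooth $k_v$-point on none of its lines. This point extends to a continuous local section, so Lemma~\ref{lem:normal} can be applied continuously in a neighbourhood. Finitely many neighbourhoods give $\mathcal G_v$. We make this set stable under right multiplication by $\diag(1,-1)$.

The matrix $\diag(\rho_v^{-1},1)$ maps $S_\Delta$ to $S_{\Delta_v}$, and it maps $\pi(J,z)$ to $\pi(J/\rho_v,z)$. By Lemma~\ref{lem:automorphisms}, after replacing $\gamma_v$ by $\gamma_v\diag(1,-1)$ if necessary,
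\[
\gamma=\lambda_v\gamma_v\diag(\rho_v^{-1},1)\iota(u_v),
\]
with $\lambda_v=u_v=1$ for almost all $v$. This is the required identity. Now take determinants and idele norms. Since $|t^\#|_K=|t|_K^2$, we obtain $1\asymp|\lambda|_K^2|\rho|^{-3}|\det u|_K^2$.
\end{proof}

Let $M\ge1$. For $g\in\GL_2(\A)$, put $J^g=gJg^{-1}/\rho$. Let $\widehat g$ be the multiple of $gu$ by a positive real scalar at the archimedean places such that
\begin{equation}\label{eq:volhat}
\vol(\widehat g)=\frac{MH(s)}{|\lambda\det u|_K}\asymp\frac M{H(s)^2}.
\end{equation}
Its action on $\widehat Y$ depends only on the class of $g$ in $\PGL_2(\A)$. By Lemma~\ref{lem:adelic} and \eqref{eq:equivariance}, the point $P$ that corresponds to $z\in Y_J(k)$ satisfies
\begin{equation}\label{eq:height}
m(P)=M\,\|\widehat gz\|^2\,\kappa(g,z),\qquad
\kappa(g,z)=\prod_v\frac{\|\gamma_v\pi(J^g_v,g_vu_vz)\|_v}{\|g_vu_vz\|_v^2}.
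\end{equation}
For $\p\notin\Sigma_0$, the local factor of $\kappa$ is at most $1$ if $J^g_\p$ is integral. It equals $1$ if $(J^g_\p,g_\p u_\p z)\in\UU(\OO_\p)$.

\begin{lemma}\label{lem:upperII}
Let $f(s)\ne0$ and $M\gg H(s)^2$. The number of $P\in X_s(k)$ with $m(P)\le M$ is $O(\LL(s)M)$ if $s\in\Ps$, and $O(M^{1+\epsilon})$ otherwise.
\end{lemma}

\begin{proof}
The adelic points $(\Delta_v,\gamma_v^{-1}P)_v$ lie in a compact subset of $\Ss(\A)$ that does not depend on $s$. By Lemma~\ref{lem:torsor}, there is a fixed compact set $\Omega\subset\UU(\A)$, with components $\UU(\OO_\p)$ outside $\Sigma_0$, such that for every $z\in Y_J(k)$ the set
\[
\{g\in\PGL_2(\A):(J^g,guz)\in\Omega\}
\]
has Tamagawa measure $\gg1$. On this set $\kappa\asymp1$, so $m(P)\le M$ implies $\|\widehat gz\|\ll1$. Let $\Omega'$ be the projection of $\Omega$ to the matrices. Since $u$ commutes with $\TT$, we can unfold \eqref{eq:bijection}. The number of points is
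\begin{equation}\label{eq:unfoldupper}
\ll\int_{\PGL_2(\A)/\TT(k)}1_{\Omega'}(J^g)\,|\{z\in Y_J(k):\|\widehat gz\|\ll1\}|\dd g.
\end{equation}
By Lemma~\ref{lem:lattice}(i) and \eqref{eq:volhat}, the cardinality is $O(M/H(s)^2)$.

The quotient $\PGL_2/\TT$ is the quadric of trace zero matrices with square $\Delta/\delta$, and its Leray form is invariant. Let $\chi$ be the character of $\TT$. We decompose $\dd g$ as in \cite{Weil}, with convergence factors $L_\p(1,\chi)$ on $\TT$ and $L_\p(1,\chi)^{-1}$ on the quadric. For $\p\notin\Sigma_0$ with $\p\nmid f(s)$, the local volume of $\rho_\p\Omega'_\p$ in the quadric is $|\rho_\p|_\p(1+\chi(\p)/\N\p)$. At the other places, we use \eqref{eq:ternary}. The volume of $\rho\Omega'$ is therefore
\[
\ll H(s)^2\prod_{\p\mid f(s)}(1+c/\N\p).
\]
If $s\in\Ps$, the torus $\TT$ is anisotropic with Tamagawa number $2$. In our normalization, $\TT(\A)/\TT(k)$ then has volume $O(L(1,\chi_s))$. This proves the first bound.

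Otherwise $\TT\cong\mathbb G_m$, and we diagonalize $J$. A stable $z=(z',z'')\in K^2$ has $z'z''\ne0$. Let $\ell',\ell''$ be the rows of $\widehat g^{-1}$. By the product formula, $\|\widehat gz\|\ll1$ implies $\|\ell'\|\gg1$ and $\|\ell''\|\gg1$. Up to a factor in $k^\times$, the quadratic form $\det(\widehat g)\ell'(w)\ell''(w)$ is $\det(w,gJg^{-1}w)$. Hence $\|\ell'\|\|\ell''\|\ll\vol(\widehat g)|\rho|^3\ll M^{3}$. Replacing $g$ by $gt$ multiplies the two norms by $|t|^{\pm3/2}$. So in each coset of $\TT(\A)$, the integrand of \eqref{eq:unfoldupper} confines $\log|t|$ to an interval of length $O(\log2M)$. This proves the second bound.
\end{proof}

\subsection{Upper bounds}

\begin{prop}\label{prop:upper}
Let $M,T\ge1$. Among the $P\in X(k)$ with $m(P)\le M$ and $H(s)\le T$, there are $O(MT^2)$ outside $Z$ and $O((MT^2)^{1+\epsilon})$ outside $E$.
\end{prop}

\begin{proof}
By \eqref{eq:m}, it suffices to treat dyadic ranges $m(P)\asymp M$, $H(s)\asymp T$. For $M\le T^2$, we use Lemma~\ref{lem:upperI}. For $M\ge T^2$, we use Lemmas~\ref{lem:upperII} and~\ref{lem:L} on the smooth fibres.

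There remain at most four singular fibres, which lie in $Z$ and are isomorphic to $S_0$. The group $\{a\in K:\Tr a=0\}$ acts on $S_0$ by $y\mapsto y+ax$. Its open orbit contains all rational points except the node. By \cite{CLT}, applied to the minimal desingularization, this orbit has $O(M^{1+\epsilon})$ points of anticanonical height $O(M)$.
\end{proof}

We also recall that $\Gamma$ has $O(V^\epsilon)$ rational points of height at most $V$, by the Mordell--Weil theorem and the theory of canonical heights.

\section{The first summation}\label{sec:first}

In this section, we prove Theorem~\ref{thm:boxes} for $\theta<2$. Put $B=MT^2$. Then $M$ and $T^2/M$ exceed fixed powers of $B$. We first sum over all $P\notin E$.

By Lemma~\ref{lem:upperI} and approximation, we may assume that $\phi\ge0$ depends only on the places of a finite set $\Sigma\supset\Sigma_0$, and that it vanishes near $E$ at each of them. On its support, $m_\Sigma=\prod_{v\in\Sigma}d_v^{-1}\asymp1$. So only the $O(M^2)$ cells with $\N\mm\asymp M$ contribute.

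For such a cell, we multiply $g_{\mm,\xi}$ by a real scalar to obtain $g$ with $\|gw\|=H(w)/(MT)$ on the cell. Then $\vol(g)\asymp T^2/M$. The contribution of the cell is $\sum_w(F1_W)(gw)$, where
\[
F(w,r)=\phi(w)\psi(a,r/a),\qquad a=\N\mm\cdot m_\Sigma(w)/M.
\]
These functions form a compact family. We call the cell \emph{skew} if $\vol(g)\min(g)<B^\eta$.

\subsection{Skew lattices}

\begin{lemma}\label{lem:skewI}
If $\eta>0$ is small in terms of $\theta$, there are $o(M^2)$ skew cells.
\end{lemma}

\begin{proof}
By \eqref{eq:numbercells}, we may ignore the cells for which the squarefull part of $\mm$ has norm larger than $B^\epsilon$. A skew cell gives a point $w\in Y(k)$, not necessarily in the cell, with
\[
\|g_{\mm,\xi}w\|\ll V,\qquad V=B^\eta M^2/T.
\]
Let $\dfr\mid\mm\OO_K$ be the ideal of least norm with $w\equiv\xi\pmod{\mm\dfr^{-1}}$. Then $\|g_{\mm,\xi}w\|=H(w)\N\dfr$. Locally, a primitive representative of $w$ times a generator of $\dfr$ is congruent modulo $\mm$ to a multiple of a representative of $\xi$. Since $C_i(tz)=N(t)C_i(z)$, this gives
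\begin{equation}\label{eq:divisibility}
\mm\mid N_{K/k}(\dfr)\,\mm(w)
\end{equation}
for $w\notin\Gamma$, where $\mm(w)$ is the modulus of the cell of $w$.

Let $\cfr$ be the ideal of $\OO_k$ of largest norm that divides $\dfr$. If $\p\,\|\,\mm$ and $\p\nmid\cfr$, then $w$ determines one of the three coordinates of $\xi$ modulo $\p$. This leaves at most two choices for $\xi$ modulo $\p$. So $(w,\dfr,\mm)$ allows $O(B^\epsilon\N\cfr)$ values of $\xi$.

Suppose that $w\notin\Gamma$. By \eqref{eq:divisibility}, the pair $(w,\dfr)$ allows $O(B^\epsilon)$ ideals $\mm$. The point $P\in X(k)$ above $w$ has $m(P)\gg M/\N\dfr$. Hence $H(w)\ll V/\N\dfr$ and $H(s)\ll V/M$. By Proposition~\ref{prop:upper}, applied to dyadic ranges of $H(s)$, there are $O(B^\epsilon V^2/(M\N\dfr))$ such points. Since $\N(\cfr\OO_K)=\N\cfr^3$, the number of cells is
\[
\ll B^\epsilon\frac{V^2}M\sum_{\N\dfr\ll V}\frac{\N\cfr}{\N\dfr}\ll B^{2\eta+\epsilon}M^2\cdot\frac M{T^2}.
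\]

If $w\in\Gamma$, there are $O(B^\epsilon)$ choices for $w$, $O(M)$ for $\mm$, and then $O(B^\epsilon)$ for $\dfr$. Moreover, $\N\cfr\ll V^{1/3}\ll B^\eta M^{1/2}$. This gives $O(B^{\eta+\epsilon}M^{3/2})$ cells. Both bounds are $o(M^2)$.
\end{proof}

\subsection{The main term}

We apply Proposition~\ref{prop:sieve} with $G=C_0C_1$ to the cells that are not skew. The divisor of $G$ is singular along $\Gamma$, and the exceptional primes are those that divide $\mm$. The relative error is
\[
O\Bigl(\frac1Q+\sum_{\p\mid\mm,\ \N\p>Q}\frac1{\N\p}\Bigr)+o(1),
\]
which is $O(1/Q)+o(1)$ on average over the cells. For a skew cell, both the sum and its expected value are $O(T^2/M)$. By Lemma~\ref{lem:skewI}, the total error is $o(MT^2)$ after we let $Q\to\infty$.

Put $m=\prod_vd_v^{-1}$ on $Y(\A)$, and $\Psi(a)=\int\psi(a,t)\,t\dd t$. The expected values $\vol(g)\sigma(F1_W)=\sigma((F1_W)\circ g)$ add up to
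\begin{equation}\label{eq:mainI}
(MT)^2\iint\phi\,\psi\Bigl(\frac mM,\frac{rM}m\Bigr)r\dd r\dd\omega_Y=T^2\int\phi\,m^2\,\Psi(m/M)\dd\omega_Y .
\end{equation}
For $\p\notin\Sigma$ and $e\ge1$, the set where $d_\p=\N\p^{-e}$ has volume $\N\p^{-2e}(1+O(\N\p^{-1/2}))$. Therefore $\int\phi\,m^{2-u}\dd\omega_Y$ is the product of $\zeta_k(u)$ and a function that is holomorphic for $\Re u>1/2$. Its residue at $u=1$ is $\omega_X(\phi)$. This follows from \eqref{eq:m}, because the $L$-functions of $\Pic(X_{\kbar})$ and $\Pic(Y_{\kbar})$ differ by the factor $\zeta_k$. By the Wiener--Ikehara theorem, \eqref{eq:mainI} equals
\[
MT^2\Bigl(\omega_X(\phi)\int\Psi(a)\dd a+o(1)\Bigr).
\]

This proves the formula for the sum over all $P\notin E$, and for every $\phi$. For large $\p$, the closed subset of $X(k_\p)$ where $\delta f(s)$ is a square has relative measure at most $2/3$, by Hasse's bound. Imposing this condition at arbitrarily many primes shows that $Z\smallsetminus E$ contributes $o(MT^2)$. Theorem~\ref{thm:boxes} follows for $\theta<2$. \qed

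\section{The second summation}\label{sec:second}

Now let $\theta>2$, and again put $B=MT^2$. Then $T$ and $M/T^2$ exceed fixed powers of $B$. By Proposition~\ref{prop:upper}, we may assume that $\phi$ depends on finitely many places. Put $\Psi(t)=\int\psi(a,t)\dd a$ and
\[
N_s=\sum_{P\in X_s(k)}\phi(P)\,\psi\Bigl(\frac{m(P)}M,\frac{H(s)}T\Bigr).
\]
The points of $E$ contribute $O(B^\epsilon T^2)$ to $\sum_sN_s$. In view of Proposition~\ref{prop:average}, it remains to prove that
\begin{equation}\label{eq:goalII}
\sum_{s\in\Ps}\bigl|N_s-M\omega_s(\phi)\Psi(H(s)/T)\bigr|=o(MT^2).
\end{equation}

Only $H(s)\asymp T$ matters. Both terms vanish if $X_s(k)=\emptyset$, by the Hasse principle. They are always $O(M\LL(s))$, by Lemma~\ref{lem:upperII} and Proposition~\ref{prop:average}. By Lemma~\ref{lem:L} and the Cauchy--Schwarz inequality, we may thus discard a set of $s$ of arbitrarily small density. So we fix a large finite set $\Sigma\supset\Sigma_0$ that contains the places on which $\phi$ depends, and we assume the following:
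\begin{itemize}
\item $X_s(k)\ne\emptyset$;
\item $\p^2\nmid f(s)$ for all $\p\notin\Sigma$;
\item $\Delta_v$ lies in a fixed compact subset of $k_v^\times$ for all $v\in\Sigma$.
\end{itemize}
From now on, constants may depend on these choices.

\subsection{Integration over the torus}

For $t\in\TT(\A)$, let $g_t=\diag(1,\rho)t$. Then $J^{g_t}$ has the components
\[
J_v=\begin{pmatrix}0&\Delta_v/\delta\\1&0\end{pmatrix}.
\]
Conjugation by $\diag(1,\rho_v)$ identifies $\TT(k_v)$ with the centralizer of $J_v$.

Let $\p\notin\Sigma$, and let $W_\p$ be the set of points of $Y(\FF_\p)$ that are not stable for $J_\p$. Then $|W_\p|\ll\N\p$. Every integral matrix of trace zero with the same square as $J_\p$ is nonscalar modulo $\p$, hence conjugate to $J_\p$ under $\GL_2(\OO_\p)$. Therefore, by Lemma~\ref{lem:torsor}, the elements of $\TT(k_\p)$ that move a given stable point to one with stable reduction form exactly one coset of $\TT(k_\p)\cap\PGL_2(\OO_\p)$. We give this subgroup volume $1$.

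For $v\in\Sigma$, we normalize the Haar measure of $\TT(k_v)$ by the generator $J_v$ of its Lie algebra. We choose a continuous function $\beta_v\ge0$ with compact support on $\UU(k_v)$ such that
\[
\int_{\TT(k_v)}\beta_v(J_v,tz)\dd t=1
\]
for all our $J_v$ and all stable $z$. This is possible because the action is free and proper, and the relevant part of the quotient is compact.

Unfolding \eqref{eq:bijection} and using \eqref{eq:height}, we obtain
\begin{equation}\label{eq:unfold}
N_s=\int_{\TT(\A)/\TT(k)}\sum_{z\in Y(k)}(F_s1_W)(\widehat g_tz)\dd t,
\end{equation}
where $F_s(z,r)$ is
\[
\phi\bigl((\gamma_v\pi(J_v,z_v))_{v\in\Sigma}\bigr)\,
\psi\Bigl(r^2\prod_{v\in\Sigma}\frac{\|\gamma_v\pi(J_v,z_v)\|_v}{\|z_v\|_v^2},\frac{H(s)}T\Bigr)\prod_{v\in\Sigma}\beta_v(J_v,z_v).
\]
All parameters range over compact sets, so the $F_s$ form a compact family. Every $z\in Y(k)$ is stable, since the cubic extension $K$ does not contain the eigenvalues of $J$.

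Let $\mu_s$ be the volume of $\TT(\A)/\TT(k)$. Let $\mathcal V_s=\vol(\widehat g_t)\asymp M/T^2$, which does not depend on $t$.

\begin{lemma}\label{lem:mainII}
We have
\[
\mu_s\mathcal V_s\,\sigma(F_s1_W)=M\omega_s(\phi)\Psi(H(s)/T),\qquad \mu_s\mathcal V_s\ll M\LL(s).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lattice}, $\mathcal V_s\sigma(F_s1_W)$ is the integral of $(F_s1_W)\circ\widehat g_1$ with respect to $\sigma$. This function is the pull-back of $\phi\cdot\psi(m/M,H(s)/T)$ from $X_s(\A)\times\RR_{>0}$, multiplied by a cutoff with integral $1$ on each $\TT(\A)$-orbit. The product with $\mu_s$ does not change if we rescale the Haar measure and the cutoff in opposite ways. So we may use the Tamagawa measure $\omega_\TT$, for which the quotient has volume $2$.

The morphism $Y_J\to X_s$ is a $\TT$-torsor, and it is surjective on adelic points. An invariant form on $\TT$ identifies the anticanonical bundle of $Y_J$ with the pull-back of that of $X_s$. Let $\varrho_v$ be the local height of $X_s$ divided by that of $Y$, under this identification. Then
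\[
\omega_{Y,v}=\varrho_v\cdot\omega_{s,v}\,\omega_{\TT,v},\qquad m=r^2\prod_v\varrho_v .
\]
The convergence factors match, because the $L$-function of $\Pic((X_s)_{\kbar})$ is $\zeta_K\cdot L(\cdot,\chi_s)$. Also, $Y_J(\A)$ has full measure in $Y(\A)$, since the complement of $Y_J$ has codimension $2$. Hence
\[
\sigma=\tfrac12\,\omega_Y\otimes\mathrm d(r^2)=\tfrac12\,\omega_s\,\omega_\TT\otimes\mathrm dm .
\]
The factor $1/2$ cancels the Tamagawa number, which gives the identity.

For the bound, take $\phi=1$ and a $\psi\ge0$ that is positive on a large compact set. Then $\sigma(F_s1_W)\gg1$, and $\omega_s(1)\ll\LL(s)$.
\end{proof}

\subsection{Skew lattices}

We call $t\in\TT(\A)/\TT(k)$ \emph{skew} if $\mathcal V_s\min(\widehat g_t)<B^\eta$. Let $\mu_s'$ be the measure of the set of skew $t$.

\begin{lemma}\label{lem:skewII}
If $\eta>0$ is small in terms of $\theta$, then $\sum_s\mu_s'=o(T^4)$.
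\end{lemma}

\begin{proof}
A skew $t$ gives a $z\in Y(k)$ with $\|\widehat g_tz\|\ll B^\eta T^2/M$. Let $P\in X_s(k)$ be its image, and let $M'=B^{2\eta}T^4/M$. Since $\kappa\ll1$, formula \eqref{eq:height} gives
\begin{equation}\label{eq:small}
m(P)\ll M',\qquad \kappa(g_t,z)^{-1}\ll M'/m(P).
\end{equation}
We claim that, for each $z$ with $m(P)\ll M'$,
\begin{equation}\label{eq:rankin}
\int_{\TT(\A)}\kappa(g_t,z)^{1/3+\epsilon}\dd t\ll B^\epsilon .
\end{equation}
The integral is a product of local integrals. We translate the variable so that the point is stable modulo $\p$ at $t=1$ for $\p\notin\Sigma$, and lies in the support of $\beta_v$ for $v\in\Sigma$.

Let $\p\notin\Sigma$. If $\p$ is inert or ramified in the splitting field of $\TT$, the local integral is at most $1$ or $2$, respectively. If $\p$ splits, we diagonalize $J_\p$ and consider $t=\diag(\varpi^n,1)$. When no $z_i$ is an eigenline modulo $\p$, the local factor of $\kappa$ is $\N\p^{-3|n|}$. In general, each eigenline contains at most one $z_i$, so the factor is at most $\N\p^{-|n|}$. The local integral is thus $1+O(\N\p^{-1-3\epsilon})$ in the first case, and $O(1)$ in general. The same argument bounds it by $O(1)$ for $v\in\Sigma$.

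The first case fails only if $P$ lies on a line of its fibre modulo $\p$. The lines of the fibres sweep out a fixed divisor of $X$, which does not contain $P$ by Lemma~\ref{lem:geometry}(iii). So the product of these primes has norm $B^{O(1)}$, and the same holds for the ramified primes. This proves \eqref{eq:rankin}.

By \eqref{eq:bijection}, \eqref{eq:small} and \eqref{eq:rankin},
\[
\sum_s\mu_s'\ll B^\epsilon\sum_{H(s)\asymp T,\ m(P)\ll M'}\Bigl(\frac{M'}{m(P)}\Bigr)^{1/3}.
\]
By Proposition~\ref{prop:upper}, the points outside $E$ contribute
\[
\ll B^\epsilon M'T^2=B^{2\eta+\epsilon}T^4\cdot\frac{T^2}M.
\]
On $E$, there are $O(B^\epsilon T^2)$ points, and they have $m(P)\gg1/T$. They contribute $O(B^\epsilon T^2(M'T)^{1/3})=O(B^{\eta+\epsilon}T^3)$. Both bounds are $o(T^4)$.
\end{proof}

\subsection{Completion of the second summation}

For the $t$ that are not skew, we apply Proposition~\ref{prop:sieve} to the inner sum in \eqref{eq:unfold}, with the squarefree form
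\[
G(z)=N(\det(z,Jz)).
\]
At each place, $G\circ\widehat g_t^{-1}$ is $N(\rho_v/\det\widehat g_{t,v})\,N(\det(z,J_vz))$. Its adelic norm is therefore $O(\mathcal V_s|\rho|^3)=B^{O(1)}$. Its divisor modulo $\p$ consists of the points for which some $z_i$ is an eigenline, and it is singular along $W_\p$. So the hypotheses hold, and the inner sum is
\[
\mathcal V_s\bigl(\sigma(F_s1_W)+O(1/Q)+o(1)\bigr).
\]
For skew $t$, the inner sum is $O(\mathcal V_s)$ by Lemma~\ref{lem:lattice}(i). With Lemma~\ref{lem:mainII}, we obtain
\[
N_s-M\omega_s(\phi)\Psi(H(s)/T)\ll\Bigl(\frac1Q+o(1)\Bigr)M\LL(s)+\frac M{T^2}\,\mu_s'.
\]
We sum over $s$ using Lemmas~\ref{lem:L} and~\ref{lem:skewII}, and let $Q\to\infty$. This proves \eqref{eq:goalII}, and hence Theorem~\ref{thm:boxes}. \qed

\section{The asymptotic formula and its leading constant}\label{sec:completion}

\subsection{Completion of the proof}

We pass from boxes to the anticanonical height by dominated convergence; a similar passage is made in \cite{TTT}. The given height is $H(P)=h(P)m(P)H(s)^2$ for a positive continuous function $h$ on $X(\A)$, and $\omega_H=h^{-1}\omega_X$.

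Let $\phi\in C(X(\A))$ and $\psi_0,\psi_1\in C_c(\RR_{>0})$ with $\int\psi_0(a)\dd a/a=1$. We insert the identity $1=\int\psi_0(m(P)/M)\dd M/M$, and we substitute $M=B^u$ and $T=(B/M)^{1/2}$. This gives
\[
\frac1{B\log B}\sum_{P\notin Z}\phi(P)\psi_1\Bigl(\frac{H(P)}B\Bigr)=\int_\RR R_B(u)\dd u,
\]
where
\[
R_B(u)=\frac1{MT^2}\sum_{P\notin Z}\phi(P)\,\psi_0\Bigl(\frac{m(P)}M\Bigr)\,\psi_1\Bigl(h(P)\frac{m(P)}M\frac{H(s)^2}{T^2}\Bigr).
\]
By \eqref{eq:m}, the function $R_B$ vanishes outside an $O(1/\log B)$-neighbourhood of $[0,1]$. By Proposition~\ref{prop:upper}, it is bounded uniformly in $B$. The same proposition extends Theorem~\ref{thm:boxes} from product functions to all continuous functions with compact support on $X(\A)\times\RR_{>0}^2$. So for $0<u<1$ with $u\ne1/2$,
\[
R_B(u)\longrightarrow\iiint\phi\,\psi_0(a)\psi_1(hat^2)\,t\dd t\dd a\dd\omega_X=\frac12\,\omega_H(\phi)\int\psi_1(b)\dd b.
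\]
Hence $\int R_B(u)\dd u$ has the same limit. We approximate the indicator of $[1/2,1]$ by functions $\psi_1$ and sum over dyadic ranges of $B$. The result is
\[
\sum_{P\notin Z,\ H(P)\le B}\phi(P)=\Bigl(\frac12\,\omega_H(\phi)+o(1)\Bigr)B\log B .
\]

\subsection{The leading constant}

The group $\Pic(X_{\kbar})$ is freely generated by the classes of the fibres of the four projections \cite[\S2.1]{KP}. The Galois group permutes them with two orbits. Hence $\rho(X)=2$ and $\beta(X)=1$.

The classes of $E$ and of a fibre $X_s$ form a basis of $\Pic(X)$. They are effective and neither is big, so they generate the effective cone. Since $-K_X=[E]+2[X_s]$,
\[
\alpha(X)=\int_0^\infty\!\!\int_0^\infty e^{-a-2b}\dd a\dd b=\frac12 .
\]
Finally, $X$ is birational to $Y$ over $k$, so it satisfies weak approximation, and $\tau_H(X)=\omega_H(1)$. The set $Z$ is thin because $f$ is separable. This completes the proof of Theorem~\ref{thm:main}. \qed

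\end{document}
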